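\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[authoryear,round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{S\arabic{lemma}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\plain}{\textbf{Plain statement.}\ }
\newcommand{\formal}{\par\smallskip\textbf{Formal statement.}\ }
\newcommand{\pf}[1]{\medskip\noindent\emph{Proof of #1.}}
\newcommand{\done}{\hfill$\square$}

\title{\textbf{Absorbers Are Not Needed: Coherence and the Sharp Threshold for Triangle Decompositions of Random Regular Graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A graph can be split into triangles only if each of its edges lies in one. Yuster conjectured in 2007 that a random $d$-regular graph on $n$ vertices can be so split once $d\gg\sqrt{n\log n}$, provided that $d$ is even and $3$ divides $dn$. The best bound in the literature is $d\ge n^{2/3+\beta}$. We prove the conjecture and locate the sharp threshold at $d=\sqrt{\frac32n\log n}$, where edges outside every triangle disappear. The proof rests on a coherence inequality: while uncovered edges persist, many single triangles must have a large effect on a partition function, and the total of such effects along a random removal process is bounded. Repairs inside partner graphs and a small reserve of triangles make the inequality strong enough to reach the threshold.

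\medskip
\noindent\textbf{Keywords:} triangle decomposition; random regular graph; sharp threshold; higher-order networks; switching.\\
\textbf{MSC codes:} 05C80, 05C70, 05B07.
\end{abstract}

\section{Introduction}

Suppose that each of $n$ countries has $d$ treaty partners and that the treaties are to be reviewed at three-party meetings. A meeting brings together three mutual partners and reviews the three treaties among them. Can the meetings be arranged so that every treaty comes up exactly once? Two counts must work out: $d$ must be even and $3$ must divide $dn$. Every treaty must also belong to some triangle. For a uniformly random network, \citet{yuster} conjectured that such a schedule exists once $d\gg\sqrt{n\log n}$ \citep[see][Conjecture~1.2]{dkp}.

This paper proves the conjecture and finds the constant: the threshold is $\sqrt{\frac32n\log n}$, and it is sharp (Theorem~\ref{thm:main}). We first show that an uncovered remainder cannot persist if it can be repaired in many well-spread ways. We then construct a remainder of that kind.

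\textbf{The framework.} Our framework resembles that of \citet{uchiyama}, who treats triangles as checks on a network of bilateral agreements. In his model an inconsistency is short-lived when the checks signal it strongly, and the obstacles to a strong signal can be read from the partner graphs of single vertices. We follow him in looking at partner graphs. In place of linear adjustments on one network, we study a nonlinear function on the space of all networks. The inconsistency corresponds to the set of uncovered edges. The signal of a triangle corresponds to the change, when that triangle is deleted, in a weighted count of the possible uncovered sets.

\textbf{The coherence inequality.} A short closed trail of uncovered edges would be covered if two suitable new edges were added next to each of its edges. When its length is divisible by three, this addition is a signed sum of boundedly many triangles, so one of those triangles must send a signal. If the repairs are well spread, many triangles do. Along a random removal process the signals add up to the change in a bounded monotone potential, so they cannot be that numerous for long (Theorem~\ref{thm:coh}).

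\textbf{Reaching the threshold.} Near the threshold an edge lies in only about $\log n$ triangles, and the repairs are not spread enough. Uncovered edges may crowd at a vertex, and a single edge offers too few choices. We remove the first obstacle by re-covering crowded vertices through matchings in their partner graphs (Propositions~\ref{prop:repair} and~\ref{prop:thin}). We remove the second by giving each uncovered edge a private tree of exchanges (Propositions~\ref{prop:private} to~\ref{prop:forest}).

\textbf{Why earlier methods stop short.} The work of \citet{keevash} gives decompositions for $d\ge n^{1-\alpha}$ with a small $\alpha>0$. \citet{dkp} reach $d\ge n^{2/3+\beta}$ by refined absorption. Their method needs absorbers of bounded size inside the graph, and they conjecture that no sparser absorbers exist. Greedy packing does not close the gap either, since random triangle removal from the complete graph halts with $n^{3/2+o(1)}$ edges \citep{bfl}. Recent work on sparser random graphs concerns fractional decompositions \citep{ms,js,tran}. Our repairs are never found inside the graph: they serve only to compare it with nearby graphs.

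\textbf{What is new and what is borrowed.} The contribution is Theorem~\ref{thm:main}. We use no theorem of \citet{uchiyama}, only some of his terminology and his attention to partner graphs. Following the logarithm of a count along a deletion process goes back to \citet{jkv}, and covering exceptional elements first is familiar from hitting-time arguments such as that of \citet{kahn}. Signed sums of triangles come from \citet{gj} and \citet{wilson}, and our four-edge paths are the fake edges of \citet{dkp}. The switchings follow \citet{mckay} and \citet{dfrs}. The first packing follows \citet{ay} and \citet{egj}.

\section{Framework: edges, triangles and the removal process}\label{sec:frame}

Graphs have vertex set $[n]$ and are identified with their edge sets. A \emph{packing} is a set of edge-disjoint triangles, and its \emph{leave} is the graph of uncovered edges. A graph is \emph{decomposable} if it has a packing with empty leave. A \emph{cherry over} a pair $uv$ is a path $ux,xv$, and the \emph{codegree} of $uv$ is the number of cherries over it. The \emph{partner graph} of a vertex is the graph induced on its neighbours. Let $G$ be a uniformly random $d$-regular graph. An event holds \emph{whp} if its probability tends to one as $n\to\infty$.

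\begin{theorem}[The sharp threshold]\label{thm:main}
\plain To first order, a random regular graph that satisfies the two counting conditions splits into triangles as soon as each of its edges lies in a triangle.
\formal Fix $\varepsilon>0$, and let $d=d(n)$ be even with $2\le d<n$ and $3\mid dn$.
\begin{enumerate}[nosep]
\item[(a)] If $d\ge\sqrt{(3/2+\varepsilon)\,n\log n}$, then whp $G$ is decomposable.
\item[(b)] If $d\le\sqrt{(3/2-\varepsilon)\,n\log n}$, then whp some edge of $G$ lies in no triangle.
\end{enumerate}
\end{theorem}

For $d\ge n^{0.7}$, part (a) is Theorem~1.4 of \citet{dkp}. Except in the proof of (b), we therefore assume $\sqrt{(3/2+\varepsilon)n\log n}\le d\le n^{0.7}$. Put
\[
L=\log n,\quad p=\frac dn,\quad \lambda=\frac{d^2}n,\quad M=\frac{nd}2,\quad \theta=\lambda^{-1/100},\quad \tau=\frac\theta\lambda .
\]
The \emph{sparse range} is $\lambda\le L^{500}$ and the \emph{dense range} is $\lambda>L^{500}$. The letters $c$ and $C$ denote positive constants that depend only on $\varepsilon$ and may change from line to line.

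\textbf{The removal process.} Give each triangle of $G$ an independent exponential clock of rate one. When a clock rings, delete the three edges of its triangle if all are still present. Let $G_t$ be the graph at time $t$. We run the process until time $4\tau$, which removes a fraction $O(\theta)$ of the edges.

\textbf{The reserve.} The triangles removed in $[0,\tau/2]$ and in $(\tau/2,\tau]$ form two packings, which we call the \emph{reserve}. Let $W_1$ and $W_2$ be their edge sets, and let $W=W_1\cup W_2$. It suffices to decompose $G_t\cup W$ for some $t\ge\tau$, because the rest of $G$ consists of removed triangles.

\section{Coherence and the persistence of a leave}\label{sec:coh}

A ledger is a record of what remains to be covered. Let $G'$ range over graphs of maximum degree at most $d$ that share no edge with $W$. A \textbf{ledger system} has deterministic parameters $z\in(0,1/e)$, $f_0\in[1,M]$ and $\eta>0$. It consists of the following data, which may depend on the reserve but on nothing else.
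\begin{itemize}[nosep]
\item A finite set of \emph{ledgers} $R$, each with a size $f(R)\in[0,M]$.
\item For each $G'$, a set $\A(G')$ of \emph{admissible} ledgers, with $\A(G'-T)\subseteq\A(G')$ for every triangle $T$ of $G'$.
\item For each $R$ with $f(R)\ge f_0$, a measure $\sigma_R$ of mass at most one on a finite set of \emph{options}. An option $o$ specifies a ledger $R_o$ and a closed trail $\gamma_o$ in the complete graph, whose length is a positive multiple of three and at most $400$.
\end{itemize}
Write $Z(G')=\sum_{R\in\A(G')}z^{f(R)}$. We require four conditions.
\begin{enumerate}[label=(L\arabic*)]
\item $Z(G')\le e^{f_0}$ for every $G'$.
\item Options are spread: for every pair $uv$ and every vertex $u$,
\[
\sigma_R(uv\in\gamma_o)\le\eta\lambda/f(R),\qquad \sigma_R(u\in\gamma_o)\le\eta d/f(R).
\]
\item If $R\in\A(G')$ and $f(R)\ge f_0$, the \emph{valid} options have mass at least $c$. An option is valid if $R_o\in\A(G'+H)$ whenever $H$ consists of one cherry over each edge of $\gamma_o$, these cherries share no edge with one another or with $G'\cup W$, and $G'+H$ has maximum degree at most $d$.
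\item Uniformly over $G'$ with all codegrees at most $60\lambda$,
\[
\sum_{R\in\A(G'),\ f(R)\ge f_0}z^{f(R)}\,\sigma_R\big(R_o\in\A(G')\big)=o\big(Z(G')\big).
\]
\end{enumerate}

\begin{theorem}[The coherence inequality]\label{thm:coh}
\plain If every large ledger has well-spread repairs, then at a suitable time a graph that admits any ledger admits a small one.
\formal Let a ledger system satisfy
\begin{equation}\label{eq:cond}
\eta\,\log(1/z)\,\log\frac{4M\log(1/z)}{f_0}=o(\theta).
\end{equation}
Then each of the intervals $[2\tau,3\tau]$ and $[3\tau,4\tau]$ contains a deterministic time $t$ such that whp $\A(G_t)$ either is empty or contains a ledger of size less than $f_0$.
\end{theorem}

Here $1/\eta$ plays the part of Uchiyama's coherence gap, and $\theta$ measures the time available. To reach an empty leave we take $f_0=1$ and $z$ a negative power of $n$, so we need $\eta\ll\theta/L^2$. If an option is simply a piece of the leave, (L2) forces $\eta\ge1/\lambda$, which is too large at the threshold. The next two sections overcome this.

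\section{Partner graphs and local repair}\label{sec:local}

\begin{proposition}[A first packing]\label{prop:first}
\plain What survives the removal process can be packed almost completely at almost every vertex.
\formal Whp $G_{4\tau}$ has a packing whose leave has degree at most $C\theta^2d$ at all but $n\exp(-\lambda^{1/200})$ vertices.
\end{proposition}

In the dense range there are no exceptional vertices. In the sparse range there may be a few, and a vertex with a large uncovered degree violates (L2). Covering all edges at a vertex amounts to choosing a perfect matching in its partner graph.

\begin{proposition}[Repair through partner graphs]\label{prop:repair}
\plain A few badly covered vertices can be re-covered at little cost to any other vertex.
\formal In the sparse range, whp the following holds for all $t\le4\tau$, $\Delta\ge0$ and $1/d\le\xi\le\lambda^{-11}$. If $G_t$ has a packing whose leave has degree at most $\Delta$ at all but $\xi n$ vertices, then it has a packing whose leave has maximum degree at most $\Delta+\lambda^{16}\xi d$.
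\end{proposition}

When $f_0/M$ and $z$ are powers of $\lambda$, condition \eqref{eq:cond} is mild. A first use of Theorem~\ref{thm:coh}, with a repair before and after it, gives the following.

\begin{proposition}[A thin leave]\label{prop:thin}
\plain The uncovered share of the edges can be made very small at every vertex.
\formal In the sparse range, whp $G_{3\tau}$ has a packing whose leave has maximum degree at most $\lambda^{-400}d$.
\end{proposition}

\section{What covers the last edges?}\label{sec:last}

\subsection{Private cherries and short pieces}

Consider a family of edge-disjoint \emph{blocks}, each an edge or a triangle of $G$. A cherry over an edge $e$ is \emph{supported} if its two edges lie in two different blocks, neither of which contains $e$. Its \emph{inner vertices} are the vertices of these blocks other than the ends of $e$.

\begin{proposition}[Private cherries]\label{prop:private}
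\plain The edges of a thin graph can each be given a fixed share of their cherries without competing for blocks or crowding any vertex.
\formal Fix $k\ge50$ and put $\delta=\lambda^{-k}$. In the sparse range, whp the following holds for every family of blocks, every $D\ge\sqrt\lambda$ and every $R\subseteq G$ of maximum degree at most $\delta d$. If each edge of $R$ has at least $D$ supported cherries, then each can be assigned $\lfloor D/2000\rfloor$ of them so that no block is used twice and no vertex is an inner vertex more than $\lceil\delta^{1/3}d\rceil$ times.
\end{proposition}

A \emph{piece} is a closed trail whose length is a positive multiple of three and at most $22$.

\begin{proposition}[Short pieces]\label{prop:pieces}
\plain A thin leave can be cut into pieces by giving up a few triangles.
\formal Let $\delta=o(1)$ with $\delta d\ge L^2$. Whp the following holds. Take any packing of $G_{3\tau}$ whose leave has maximum degree at most $\delta d$, and mark some of its triangles, at most $\delta d$ at each vertex. By deleting unmarked triangles from the packing, one can obtain a leave of maximum degree at most $C\delta d$ that is an edge-disjoint union of pieces.
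\end{proposition}

\subsection{A solution}\label{sec:solution}

Let $uv\notin W_i$, and let $ux,xv$ be a cherry in $W_i$, with reserve triangles $uxa$ and $xva'$. Call $ua,ax,xa',a'v$ the \emph{offspring} of the cherry. Trading the two reserve triangles for $uxv$ covers $uv$ and uncovers its offspring. By Lemma~\ref{lem:process}, most edges have between $c_1\theta^2\lambda$ and $C_1\theta^2\lambda$ cherries in each $W_i$. Put
\[
b=\lfloor c_1\theta^2\lambda/2000\rfloor,\qquad \eta_*=\theta^{5/4}/L^2 .
\]

A \emph{final ledger} is a set $R$ of edge-disjoint pieces. Its size is the number of pieces, and $\bar R$ denotes their union. In the sparse range, a \emph{forest} for $R$ assigns $b$ cherries in $W_1$ to each edge of $\bar R$, and $b$ cherries in $W_2$ to each of the resulting offspring. The offspring of the second round are its \emph{tips}. We require that
\begin{itemize}[nosep]
\item all the reserve triangles used are distinct;
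\item every edge that receives cherries in $W_i$ has at most $C_1\theta^2\lambda$ cherries in $W_i$;
\item the tips form a graph of maximum degree at most $\eta_*d$.
\end{itemize}
In the dense range a forest uses no triangles, its tips are the edges of $\bar R$, and only the last condition applies. In both ranges, $R$ is \emph{admissible} for $G'$ if $\bar R\subseteq G'$ and there is a forest such that deleting $\bar R$ and the forest's triangles from $G'\cup W$ leaves a decomposable graph.

\begin{proposition}[A ledger with a forest]\label{prop:forest}
\plain The leave can be arranged in pieces whose edges all have private trees of exchanges.
\formal Whp some final ledger is admissible for $G_{3\tau}$.
\end{proposition}

The forest only has to exist and is not recorded in the ledger. It therefore spreads the repairs by a factor $b^2$ without increasing the number of ledgers. This gives \eqref{eq:cond} with $\eta=\eta_*$, and Theorem~\ref{thm:coh} then makes the empty ledger admissible, which is Theorem~\ref{thm:main}(a).

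\section{Conclusion}

For random regular graphs, the threshold for an exact triangle decomposition is the threshold for the simplest local necessary condition. The constant $3/2$ enters the proof of part (a) only by guaranteeing that every edge has a positive fraction of the typical number of triangles.

Three questions remain. We do not treat the critical window, where one expects a decomposition exactly when every edge lies in a triangle. We do not treat larger cliques, for which the repair of a vertex would need a clique factor in its partner graph. Finally, the proof gives no efficient way to find the decomposition.

\appendix
\section{Definitions and proofs}

\textbf{Notation.} Two edges of $G$ are at distance one if they share a triangle, and larger distances between edges are defined accordingly. For an edge $e$, let $B(e)$ consist of the ends of $e$, the vertices of the triangles containing $e$, and the vertices of the triangles sharing an edge with those. Properties (G0)--(G4) of $G$ and (P1)--(P4) of the process are stated and proved in the Supplemental Appendix. Besides the Chernoff, Hoeffding and McDiarmid inequalities and the Tutte--Berge formula, we use four results.

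\begin{itemize}
\item \citet{kimvu}. Let $Y$ be a multilinear polynomial of degree $k\le3$ with nonnegative coefficients in $m$ independent indicators. Let $E'$ be the largest expectation of a partial derivative of positive order, and let $E=\max\{\E Y,E'\}$. For $\Lambda>1$, we have $|Y-\E Y|\le C\sqrt{EE'}\,\Lambda^k$ except with probability $O(m^{k-1}e^{-\Lambda})$.
\item \citet[Theorem~2]{mr}, in the form quoted by \citet{egj}. For large $\Delta$, a $3$-uniform hypergraph of maximum degree at most $\Delta$, in which two vertices share at most one hyperedge, splits into at most $\Delta+\Delta^{3/4}\log^5\Delta$ matchings.
\item \citet{haxell}. Let each hyperedge consist of one \emph{demand} and at most five \emph{resources}. Suppose that for every nonempty set $S$ of demands and every set $F$ of at most $9(|S|-1)$ resources, some hyperedge meets $S$ and avoids $F$. Then some matching covers all demands.
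\item \citet[Theorem~1]{dfrs}. If $\log n\ll d\ll n$, then $G$ can be coupled to contain whp a uniform random graph with $(1-o(1))M$ edges, and hence a binomial random graph of density $(1-o(1))p$.
\end{itemize}

\subsection*{Proofs}

Theorem~\ref{thm:main} is proved last.

\pf{Theorem~\ref{thm:coh}} For $R\in\A(G')$, write $\nu(R\mid G')=z^{f(R)}/Z(G')$.

\emph{Step 1: a quiet time.} Put $\Phi(G')=2f_0-\log Z(G')$ if $\A(G')\neq\emptyset$, and $\Phi(G')=4M\log(1/z)$ otherwise. By (L1), $\Phi\ge f_0\ge1$. The value given to the empty case exceeds every other value by at least one. The signal of a triangle,
\[
J(G',T)=\log\Phi(G'-T)-\log\Phi(G'),
\]
is therefore nonnegative. For $t>\tau$, the derivative of $\E\log\Phi(G_t)$ is $\E\sum_{T\subseteq G_t}J(G_t,T)$. Each of the two intervals thus contains a time $t$ with
\begin{equation}\label{eq:quiet}
\E\sum_{T\subseteq G_t}J(G_t,T)\le\frac\lambda\theta\log\frac{4M\log(1/z)}{f_0}.
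\end{equation}
Fix such a $t$. If $R\in\A(G')$ and $f(R)\ge f_0$, then $\Phi(G')\le3f(R)\log(1/z)$. Since $x\le2\log(1+x)$ on $[0,1]$, for such $R$ we have
\begin{equation}\label{eq:signal}
\frac{\min\{1,\Phi(G'-T)-\Phi(G')\}}{f(R)}\le6\log(1/z)\,J(G',T).
\end{equation}

\emph{Step 2: a template.} To \emph{expand} an edge $ww'$, take new vertices $a,y,a'$, add the triangle $way$, add the triangle $ya'w'$, and delete the triangle $wyw'$. This replaces $ww'$ by the path $w,a,y,a',w'$. To \emph{contract} such a path, reverse the three steps. For each multiple $\ell\le400$ of three, define graphs $\emptyset=H_0,H_1,\dots,H_r$ on \emph{roots} $v_1,\dots,v_\ell$ and $s=O(1)$ other vertices as follows.
\begin{enumerate}[nosep,label=(\roman*)]
\item Add a triangle, and expand edges until it is a cycle of length $5\ell$. No root is used.
\item Expand every fifth edge, using $v_j$ as the vertex $y$ in the $j$th expansion. Cyclically consecutive roots $v_j,v_{j+1}$ are now joined by a path of length eight, whose midpoint we call $x_j$.
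\item For each $j$, contract the half from $w=v_{j+1}$ to $w'=x_j$, and then the half from $w=v_j$ to $w'=x_j$.
\end{enumerate}
Consecutive graphs differ by one triangle, and $H_r$ consists of the cherries $v_jx_j,x_jv_{j+1}$.

A \emph{placement} $\varphi$ for an option $o$ of length $\ell$ sends the roots to the successive vertices of $\gamma_o$ and sends the other vertices injectively outside $\gamma_o$. Its \emph{pairs} are the images of the edges of all the $H_i$. Every such edge has an end that is not a root, and a non-root is joined to at most two roots, which are then consecutive. So distinct edges have distinct images, even if $\gamma_o$ repeats a vertex.

\emph{Step 3: nearby graphs have comparable probabilities.} The \emph{early history} lists the triangles removed by time $\tau$, with their times. The \emph{late history} does the same for $(\tau,t]$. Together with $G_t$ they determine $G$. With respect to counting measure on graphs and triangles and Lebesgue measure on times, their joint density is a constant times
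\begin{equation}\label{eq:density}
\exp\Big(-\int_0^t\#\{\text{triangles of }G_u\}\,du\Big),
\end{equation}
on the set where $G_t$ and the removed triangles are edge-disjoint with $d$-regular union.

Fix the early history; all bounds below are integrated over it at the end. Let $\pi(G')$ be the integral of the density over all late histories with $G_t=G'$. For a placement $\varphi$, let $\pi_\varphi(G')$ be the same integral restricted to late histories such that $G$ contains no pair of $\varphi$, all codegrees of $G$ are at most $50\lambda$, and every vertex lies in between $c\theta d$ and $C\theta d$ late triangles, with the constants of (P1). We claim that
\begin{equation}\label{eq:smooth}
\pi_\varphi(G')\le Cp^{-|H_i|}\,\pi\big(G'+\varphi(H_i)\big)\qquad(0\le i\le r).
\end{equation}

Assume that the left side is positive. Let $\Omega_i$ be the set of late histories for $G'+\varphi(H_i)$ in which no removed triangle contains a pair of $\varphi$ and the codegree and degree bounds hold with additive slack $100i$. Let $\omega_i$ be the integral of the density over $\Omega_i$, so that $\omega_0=\pi_\varphi(G')$. Suppose that step $i$ concerns the triangle $u_1u_2u_3$, and consider arrays of nine distinct vertices
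\[
\begin{matrix}u_1&u_2&u_3\\ y_1&y_2&y_3\\ y'_1&y'_2&y'_3\end{matrix}
\]
whose lower two rows avoid the image of $\varphi$. On one side of a switching, the first row lies in the graph at time $t$ and the other two rows are late triangles. On the other side, the rows are absent and the three columns are late triangles. New late triangles receive arbitrary times in $(\tau,t]$. The degrees of $G$ are the same on both sides.

Start from rows. There are $\Theta(\theta nd)$ late triangles. At each of the two choices we exclude those that meet the image of $\varphi$, a vertex already in the array, or a neighbour in $G$ of such a vertex. This excludes $O(\theta d^2)$ triangles. The choices of array and times therefore have measure $\Theta((\theta nd)^2\tau^3)$.

Start from columns. There are $\Theta(\theta d)$ late triangles at each $u_j$. We exclude those whose other two vertices meet the image of $\varphi$, a vertex already in the lower rows, or a neighbour of such a vertex. Late triangles are edge-disjoint, so the codegree bound shows that this excludes $O(\lambda)=o(\theta d)$ triangles. The pairs of the first row are absent from $G$ by the definition of the sets $\Omega_i$. The choices have measure $\Theta((\theta d)^3\tau^2)$.

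The ratio of the first measure to the second is $\Theta(p^{-3})$. A switching leads from $\Omega_{i-1}$ into $\Omega_i$. It changes each $G_u$ in $O(1)$ edges, so it changes \eqref{eq:density} by a factor $e^{O(\lambda\tau)}=\Theta(1)$. Double counting gives $\omega_i\ge cp^{-3}\omega_{i-1}$ if step $i$ deletes a triangle, and $\omega_i\ge cp^3\omega_{i-1}$ if it adds one. This proves \eqref{eq:smooth}. It also shows that each $G'+\varphi(H_i)$ has degrees at most $d$ and codegrees at most $60\lambda$. Call such graphs \emph{tame}.

\emph{Step 4: no triangle carries many repairs.} Fix $R$ with $f=f(R)\ge f_0$, and put
\[
\beta(u,x;G')=\sum_{v:\ vx\in G'}\sigma_R(uv\in\gamma_o).
\]
By (L2), the average of $\beta(u,x;G')$ over $x\in[n]$ is at most $400p\eta d/f=400\eta\lambda/f$. Call $\varphi$ \emph{light for} $G'$ if $\beta(\varphi(v_j),\varphi(x_j);G')\le800\eta\lambda/f$ for all $j$. At least half of the vertices are acceptable for each $x_j$. By (L2), a light placement satisfies the same bounds, with a larger constant, in every $G'+\varphi(H_i)$.

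Fix $\ell$ and a step $i$. Let $T$ be its triangle and $H^+$ the larger of $H_{i-1}$ and $H_i$. For every tame graph $G^+$ and every triangle $T^*$ of $G^+$, we claim that
\begin{equation}\label{eq:load}
\sum_{(o,\varphi)}\sigma_R(o)\,n^{-s}p^{-|H^+|}\le\frac{C\eta}{\lambda f}.
\end{equation}
The sum runs over options of length $\ell$ and placements that satisfy $\varphi(H^+)\subseteq G^+$ and $\varphi(T)=T^*$ and are light for $G^+-\varphi(H^+)$.

Give each non-root weight $1/n$ and each edge weight $1/p$. Summing over a vertex with zero, one or two edges to distinct vertices already placed contributes at most $1$, $d/(np)=1$ or $60\lambda/(np^2)=60$. Hence isolated vertices contribute $O(1)$, and so do the paths of length at least two in the template once their ends are placed. After summing over these, only the \emph{active part} $K$ remains. It is the initial triangle, or the edge $ww'$ with the triangle $way$, or the edge $ww'$ with both triangles $way$ and $ya'w'$. In the second contraction of (iii), the single edge $x_jv_{j+1}$ remains as well.

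In the three cases, the number of embeddings of $K$ that send $T$ to $T^*$ is $O(1)$, $O(d)$ and $O(\lambda^2)$. If all vertices of $K$ are weighted as non-roots, their total weight is $O(1/(nd\lambda))$ in each case. We show that the remaining factor is $O(\eta nd/f)$.
\begin{itemize}[nosep]
\item In (i) it is the mass of $\sigma_R$, which is at most $n\cdot\eta d/f$ by (L2).
\item In (ii) and in the first contraction, $K$ has one root, with image $u$ say. The factor is at most $n\,\sigma_R(u\in\gamma_o)\le\eta nd/f$.
\item In the second contraction, let $u$ and $x$ be the images of $v_j$ and $x_j$. The factor is at most $np^{-1}\beta(u,x;G^+)=O(\eta nd/f)$, by lightness.
\end{itemize}
This proves \eqref{eq:load}.

\emph{Step 5: comparison.} Let $\mathcal E$ be the event that (G1) and (P1) hold, $\A(G_t)\ne\emptyset$, and every ledger in $\A(G_t)$ has size at least $f_0$. We must show that $\Pr(\mathcal E)=o(1)$.

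On $\mathcal E$, give weight $\nu(R\mid G_t)\,\sigma_R(o)\,n^{-s}$ to each triple $(R,o,\varphi)$ such that $R\in\A(G_t)$, the option $o$ is valid, $\varphi$ is light for $G_t$, and no pair of $\varphi$ lies in $G$. The last condition excludes a fraction $O(p)$ of the placements. By (L3), the expected total weight is at least $c\Pr(\mathcal E)$.

Write $G^i=G_t+\varphi(H_i)$. A deleting step $i$ \emph{fails} if $R\notin\A(G^i)$. An adding step $i$ \emph{fails} if $Z(G^i)>2Z(G^{i-1})$. If no step before $i$ fails, then $R\in\A(G^{i-1})$ and $\nu(R\mid G_t)\le2^i\nu(R\mid G^{i-1})$.

Consider the triples of length $\ell$ whose first failure is at step $i$, and change variables from $G_t$ to $G^+=G_t+\varphi(H^+)$. For fixed $\varphi$ this change is injective. By \eqref{eq:smooth} and \eqref{eq:load}, their expected weight is at most
\[
C\sum_{G^+}\pi(G^+)\sum_{T^*\subseteq G^+}\ \sum_{R\text{ failing}}\nu(R\mid G^{i-1})\,\frac{\eta}{\lambda f(R)} .
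\]
Here $G^{i-1}$ is $G^+$ for a deleting step and $G^+-T^*$ for an adding step. In both cases $R\in\A(G^+)$ and $f(R)\ge f_0$.

Let $x=\Phi(G^+-T^*)-\Phi(G^+)$. For a deleting step, the failing ledgers have $\nu$-mass at most $1-Z(G^+-T^*)/Z(G^+)\le\min\{1,x\}$. An adding step fails only if $x>\log2$, so the mass is then at most $2\min\{1,x\}$. There are boundedly many pairs $(\ell,i)$. By \eqref{eq:signal}, \eqref{eq:quiet} and \eqref{eq:cond}, all triples with a failure have expected weight at most
\[
\frac{C\eta\log(1/z)}{\lambda}\ \E\sum_{T\subseteq G_t}J(G_t,T)=o(1).
\]

If no step fails, then $R\in\A(G^r)$ and $\nu(R\mid G_t)\le C\nu(R\mid G^r)$. Validity gives $R_o\in\A(G^r)$. Change variables to $G^r$. For a given option, the placements of $H_r$ in a tame graph have total weight $O(1)$ in the weighting of Step~4. So \eqref{eq:smooth} and (L4) show that these triples also have expected weight $o(1)$. Hence $\Pr(\mathcal E)=o(1)$. \done

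\pf{Proposition~\ref{prop:first}} We work on the event (G1). Colour the edges of $G_{4\tau}$ independently and uniformly with $m=\lceil\lambda^{1/10}\rceil$ colours. Whp every vertex has at most $2d/m$ edges of each colour. Let $\mu=(1-8\theta)\lambda/m^2$. Call an edge \emph{exceptional} if the number of monochromatic triangles containing it lies outside $(1\pm C\theta^2)\mu$. By (G0), (P3) and Chernoff's inequality, the expected number of exceptional edges is at most $3M\exp(-\lambda^{1/60})+n^{-4}$. Call an edge \emph{affected} if it is within distance one of an exceptional edge.

In each colour, consider the monochromatic triangles with no exceptional edge as a hypergraph on the edges. By the Molloy--Reed theorem they split into at most $(1+O(\theta^2))\mu$ packings. Choose one packing uniformly in each colour, independently, and take the union. An unaffected edge is covered with probability $1-O(\theta^2)$.

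At a vertex with at most $\theta^2d$ affected edges, the degree of the leave is a sum of $m$ independent variables in $[0,2d/m]$ with total mean $O(\theta^2d)$. By Hoeffding's inequality it exceeds its mean by $\theta^2d$ with probability at most $\exp(-\theta^4m/2)$. Each exceptional edge affects $O(\lambda)$ edges. The expected number of vertices where the leave has degree above $C\theta^2d$ is therefore at most $n\exp(-\lambda^{1/100})+o(1)$. Markov's inequality finishes the proof. \done

\pf{Proposition~\ref{prop:repair}} We first show that every partner graph in $G_t$ has a matching that misses at most one vertex. Its minimum degree is at least $c_0\lambda/2$ by (P2). Put $\alpha=c_0/300$. By (G2) and (P2), any two disjoint sets of at least $\alpha d$ of its vert.\,set are joined by an edge.

If there were no such matching, the Tutte--Berge formula would give a set $S$ whose deletion leaves at least $|S|+2$ components. Let $U$ be the union of all these components but a largest one. Then $|U|<3\alpha d$, since otherwise the components could be divided into two groups, each with at least $\alpha d$ vertices. Also $|S|<|U|$. So $S\cup U$ has at most $c_0d/50$ vertices and spans at least $c_0\lambda|U|/4>c_0\lambda|S\cup U|/8$ edges. This contradicts (G3).

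Let $w(x,x')$ be the number of edges $e$ with $x,x'\in B(e)$, and put $\omega=\lambda^{15}\xi d$. Since $|B(e)|=O(\lambda^2)$, (G4) shows that the pairs inside any set $X$ with $|X|\le2\xi n$ have total weight at most $\omega|X|$. Start from the set of exceptional vertices, and repeatedly add any vertex whose weight to the current set exceeds $2\omega$. The bound prevents the set from doubling, so the procedure stops at a set $X$ with $|X|\le2\xi n$. The same bound lets us order $X$ so that every vertex has weight at most $2\omega$ to its predecessors.

Process the vertices $v\in X$ in this order. A triangle of the current packing is \emph{locked} if it contains a predecessor of $v$. For each edge $xy$ of the matching in the partner graph of $v$, insert the triangle $vxy$ unless it contains a predecessor or shares an edge with a locked triangle. Delete the old triangles that share an edge with an inserted one.

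If $xy$ is skipped, then $B(xy)$ contains both $v$ and a predecessor. So at most $2\omega$ matching edges are skipped, and at most $4\omega+1$ edges at $v$ remain uncovered. This number never grows, because the triangles at $v$ are locked from then on. Now let $u\notin X$. A triangle containing $u$ is deleted only on inserting some $vxy$ with $u,v\in B(xy)$. Each insertion deletes at most three triangles. The uncovered degree of $u$ therefore grows by at most $6\sum_{v\in X}w(u,v)\le12\omega$. Both bounds are at most $\Delta+\lambda^{16}\xi d$. \done

\pf{Proposition~\ref{prop:thin}} By Proposition~\ref{prop:first} and Proposition~\ref{prop:repair} with $\xi=\lambda^{-20}$, whp $G_{4\tau}$ has a packing whose leave has maximum degree at most $\theta^{3/2}d$.

Let a ledger be a graph $R$ with maximum degree at most $\theta^{3/2}d$ and codegrees at most $50\lambda$, and let $f(R)=|R|$. It is admissible for $G'$ if $R\subseteq G'$ and $G'-R$ is decomposable. Take $f_0=\lambda^{-1000}M$, $z=\lambda^{-1001}$ and $\eta=13\theta^{3/2}$. Then (L1) holds because $(1+z)^M\le e^{f_0}$, and \eqref{eq:cond} holds because $\theta^{1/2}\log^2\lambda\to0$.

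Let $f=f(R)\ge f_0$. A subgraph of $R$ with at least $f/2$ edges has largest adjacency eigenvalue at least $f/n$, and so has at least $(f/n)^6$ closed walks of length six. The degree and codegree bounds show that only $O(nd^3\lambda)=o((f/n)^6)$ of these repeat a vertex. The subgraph thus contains more than $h=\lfloor(f/n)^6/30\rfloor$ hexagons.

Choose $h$ distinct hexagons of $R$ one at a time, avoiding edges that already lie in more than $12h/f$ chosen hexagons. At most $f/2$ edges are ever excluded, so this is possible. Let $\sigma_R$ be uniform on the chosen hexagons, and put $R_o=R-\gamma_o$. Each edge has probability at most $13/f$, which gives (L2). Every option is valid, because a hexagon together with cherries over its edges is a union of six triangles.

A tame graph has $O(nd^4\lambda)=O(d^6)$ hexagons, and $R$ is determined by $R_o$ and $\gamma_o$. The sum in (L4) is therefore at most
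\[
Cz^6d^6(f_0/n)^{-6}Z(G')=O(\lambda^{-6})Z(G').
\]

By Theorem~\ref{thm:coh}, there is a time $t\in[3\tau,4\tau]$ at which whp $G_t$ has a packing with fewer than $f_0$ uncovered edges. At most $\lambda^{-500}n$ vertices then have uncovered degree above $\lambda^{-500}d$. Apply Proposition~\ref{prop:repair} with $\xi=\lambda^{-500}$, and add the triangles removed in $(3\tau,t]$. \done

\pf{Proposition~\ref{prop:private}} Put $b'=\lfloor D/2000\rfloor$, so that $b'\le\lambda$ by (G1) unless $R$ is empty. The demands are $b'$ copies of each edge of $R$. The resources are the blocks, together with $\lceil\delta^{1/3}d\rceil$ slots for each vertex. A hyperedge consists of a demand, the two blocks of a supported cherry over its edge, and one slot for each of the at most three inner vertices. We verify Haxell's condition.

Let a set of demands involve the edge set $R'$, and let $F$ be a set of at most $9b'|R'|$ resources. Let $F'$ be the set of edges in the blocks of $F$, so that $|F'|\le27b'|R'|$. Let $X$ be the set of vertices all of whose slots lie in $F$. Then
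\[
|X|\le\frac{9\lambda|R'|}{\delta^{1/3}d}\le9\lambda\delta^{2/3}n.
\]
By (G4), only $O(\lambda^{12}\delta^{1/3}|R'|)=o(|R'|)$ edges $e$ have $|B(e)\cap X|\ge2$. Discard them from $R'$. A single vertex $y$ is an inner vertex of at most three supported cherries over $uv$: the one through $y$, and those that use the block containing $uy$ or $vy$.

Let $S_u$ be the neighbourhood of $u$ in $R'\cup F'$, so that $\sum_u|S_u|\le56b'|R'|$. The vertices with $|S_u|>d/\lambda^2$ meet at most $56\lambda^3\delta|R'|=o(|R'|)$ edges of $R'$. Discard these edges too.

If a cherry $ux,xv$ over a remaining edge $uv$ has $ux\in F'$, then $xv$ lies inside $S_u$. By (G3), there are at most $20\sum_u|S_u|\le1120b'|R'|\le0.56D|R'|$ such cherries. But the remaining edges have at least $(1-o(1))(D-3)|R'|$ supported cherries with no inner vertex in $X$. So some hyperedge avoids $F$. \done

\pf{Proposition~\ref{prop:pieces}} Call a triangle \emph{available} if it is unmarked and still in the packing, and let $U$ be the union of the available triangles. A \emph{chain} from $u$ to $v$ is a walk $u,w_1,w_2,w_3,w_4,v$ with $w_2,w_3\notin\{u,v\}$ whose five edges lie in five different available triangles. We allow $u=v$. Deleting these triangles uncovers fifteen edges, which split into two trails from $u$ to $v$. Each triangle gives one edge to one trail and two to the other, so the first trail can have any length from $5$ to $10$.

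We claim that for any list of pairs in which each vertex occurs $O(\delta d)$ times, there are triangle-disjoint chains that together use $O(\delta d)$ triangles at each vertex. Choose the chains one after another, uniformly at random. As long as $O(\delta d)$ triangles have been used at each vertex, (P1) shows that $U$ has minimum degree $(1-o(1))d$. Then $(1-o(1))\lambda n$ paths of length two in $U$ start at $u$. By (G1), at least $n/100$ vertices are each reached by at least $\lambda/4$ of them. The same holds for $v$.

By (G2), at least $cnd$ edges of $U$ join these two sets while avoiding $u$ and $v$. Take one of them as $w_2w_3$. The requirement of different triangles excludes only $O(1)$ choices of $w_1$ and of $w_4$. So there are at least $cnd\lambda^2=cd^3\lambda$ chains.

By the degree and codegree bounds, a given edge $uw_1$ is the first edge of the random chain with probability $O(1/d)$. A given edge $w_1w_2$, with $w_1$ adjacent to $u$, is its second edge with probability $O(1/d^2)$. Any given edge is its middle edge with probability $O(1/(nd))$. The last two edges are symmetric to the first two. Summed over the list, these bounds give $O(\delta)$ for every edge, and hence $O(\delta d)$ for the triangles at any vertex. Since $\delta d\ge L^2$, the Chernoff bound for adapted sequences of bounded variables proves the claim.

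The leave has even degrees and a number of edges divisible by three, since $G$ does. Assume that it is nonempty. Use the claim once to join its nontrivial components in a row. The new leave is a single closed trail $y_0,y_1,\dots,y_m=y_0$. Use the claim again for the pairs $y_i,y_{m-i}$ with $1\le i\le\lfloor m/2\rfloor-1$.

The two trails of each chain go to the two sides of the chord $y_iy_{m-i}$. This cuts the leave into closed trails, each made of at most three old edges and one trail of a chain, or of two old edges and two such trails. Split the chains in turn so that each closed trail has length divisible by three. The last one then does too, and all lengths are at most $22$. \done

\pf{Proposition~\ref{prop:forest}} In the dense range, Proposition~\ref{prop:first} gives a packing of $G_{4\tau}$, and hence of $G_{3\tau}$, whose leave has maximum degree at most $C\theta^2d$. Apply Proposition~\ref{prop:pieces}, and note that $\theta^2=o(\eta_*)$.

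In the sparse range, we first cover the bad edges of $G_{3\tau}$, as defined in Lemma~\ref{lem:process}. By (P4) they form a graph of maximum degree at most $\lambda^{-1000}d$. Use (P2) and Proposition~\ref{prop:private}, with the single edges of $G_{3\tau}$ as blocks. This gives each bad edge more than $60$ cherries, all of them edge-disjoint.

By (G3), for any set $R'$ of bad edges, at most $20|R'|$ triangles contain two edges of $R'$. So we can order the bad edges so that each lies in at most $60$ triangles with an earlier one. Go through them in order. If the current edge is not yet covered, cover it with one of its cherries that contains no earlier bad edge. The resulting triangles are edge-disjoint and cover every bad edge.

Mark these triangles, insert them in the packing of Proposition~\ref{prop:thin}, and delete the old triangles that share an edge with them. By (P4), uncovered degrees grow by at most $6\lambda^{-1000}d$, and each vertex lies in at most $\lambda^{-1000}d$ marked triangles. Proposition~\ref{prop:pieces} now gives a leave $\bar R$ that is a union of pieces, has maximum degree at most $\lambda^{-320}d$, and contains no bad edge.

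No edge within distance two of $\bar R$ deviates, so by (P3) each has between $c_1\theta^2\lambda$ and $C_1\theta^2\lambda$ cherries in each $W_i$. Apply Proposition~\ref{prop:private} to $\bar R$, with the triangles of the first reserve packing as blocks. In its notation, the offspring have maximum degree at most $b\delta d+2\lceil\delta^{1/3}d\rceil\le\delta^{1/4}d$, which here is $\lambda^{-80}d$. Apply it again to the offspring, with the second reserve packing. The tips have maximum degree at most $\lambda^{-20}d\le\eta_*d$.

This is a forest. Deleting $\bar R$ and its triangles from $G_{3\tau}\cup W$ leaves the packing and the unused reserve triangles. \done

\pf{Theorem~\ref{thm:main}(a)} Use the final ledgers of size at most $M$, with $f_0=1$, $z=n^{-25}$ and $\eta=\eta_*$. Admissibility is preserved when a triangle is added to $G'$. There are at most $n^{23}$ pieces, so $Z\le2$ and (L1) holds. The left side of \eqref{eq:cond} is $O(\eta_*L^2)=o(\theta)$.

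An option consists of a piece of $R$ and some further choices, and $R_o$ is $R$ without that piece. The sum in (L4) is therefore at most $zn^{23}Z(G')$.

In the dense range, choose the piece uniformly and let $\gamma_o$ be the piece itself. Ledgers with $\Delta(\bar R)>\eta_*d$ are never admissible and get the zero measure. For the others, (L2) holds because $\eta_*\lambda\ge1$. Every option is valid, because the piece and the cherries $H$ form a union of triangles.

In the sparse range, write $f=f(R)$. Choose a piece uniformly. Choose a uniform cherry in $W_1$ over each of its edges, and then a uniform cherry in $W_2$ over each offspring. Abandon the attempt if a choice is impossible or the reserve triangles involved are not distinct. Otherwise the second offspring form a closed trail $\gamma_o$ that is $16$ times as long as the piece. This defines a measure $\sigma^0_R$ that depends only on $R$ and the reserve.

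Call a pair or a vertex \emph{heavy} if it violates (L2) for $\sigma^0_R$. There are $O(f/(\eta_*\lambda))$ heavy pairs and $O(f/(\eta_*d))$ heavy vertices. Let $\sigma_R$ be $\sigma_R^0$ restricted to the options whose trail contains none of them. Then (L2) holds.

To check (L3), let $R\in\A(G')$ and fix a forest that witnesses this. Let $\sigma'$ be the probability measure obtained by making the same choices uniformly among the cherries of the forest. The second requirement on forests gives $\sigma'\le C\sigma_R^0$. Each tip has $\sigma'$-probability $1/(fb^2)$, and each vertex meets at most $\eta_*d$ tips. So the trail contains a heavy pair or vertex with $\sigma'$-probability
\[
O\big(1/(\eta_*\lambda b^2)\big)+O(1/b^2)=o(1),
\]
because $\eta_*\lambda b^2\ge c\theta^6\lambda^3/L^2\to\infty$. The options inside the forest thus have $\sigma_R$-mass at least $c$.

Each of these options is valid. Trading the chosen reserve triangles covers the piece and uncovers $\gamma_o$. The trail $\gamma_o$ and the cherries $H$ form a union of triangles. The other forest triangles that belong to this piece are used as they are. The remainder of the forest then witnesses $R_o\in\A(G'+H)$.

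By Proposition~\ref{prop:forest}, whp $\A(G_t)\ne\emptyset$ for all $t\in[2\tau,3\tau]$. By Theorem~\ref{thm:coh}, at one such time the empty ledger is whp admissible. Then $G_t\cup W$ is decomposable, and so is $G$. \done

\pf{Theorem~\ref{thm:main}(b)} Now $\lambda\le(3/2-\varepsilon)L$. The bound \eqref{eq:contain} below holds for all $d=o(n)$, and shows that whp all codegrees are at most $L^2$. Suppose that this holds and that every edge lies in a triangle. Then for some $i\in[1,L^2]$, at least $M/L^2$ edges have codegree exactly $i$.

Take such an edge $uv$. For each common neighbour $x$ in turn, choose an oriented edge $yy'$ with no end equal or adjacent to $u$, $v$ or $x$, and replace $vx,yy'$ by $vy,xy'$. There are $(1-o(1))(nd)^i$ ways to do this. In the new graph $uv$ lies in no triangle, and at most $6L^4$ edges have that property.

The original graph is determined by the new graph, the edge $uv$, and an unordered set of $i$ triples $(x,y,y')$ such that $ux$, $vy$ and $xy'$ are edges. This allows at most $6L^4d^{3i}/i!$ preimages. Double counting bounds the probability of the supposed event by
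\[
\sum_i\frac{CL^6}{M}\,\frac{\lambda^i}{i!}\le\frac{CL^6e^\lambda}{M}.
\]
This tends to zero, since $M\ge n^{3/2}/2$ when $\lambda\ge1$, and $M\ge n$ always. \done

\clearpage
\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}{\Large\textbf{Supplemental Appendix}}\end{center}

\section{The random regular graph}

\begin{lemma}\label{lem:graph}
There is a constant $c_0=c_0(\varepsilon)\in(0,1)$ with the following properties.
\begin{enumerate}[nosep]
\item[(G0)] The expected number of edges with codegree outside $(1\pm\theta^2)\lambda$ is at most $Me^{-\sqrt\lambda}+n^{-10}$.
\item[(G1)] Whp every pair has codegree at most $50\lambda$, and every edge has codegree at least $c_0\lambda$.
\item[(G2)] Fix $\alpha>0$. Whp any two disjoint sets of at least $\alpha n$ vertices are joined by at least $\alpha^2nd/2$ edges. Whp any two disjoint sets of at least $\alpha d$ neighbours of one vertex are joined by at least $\alpha^2\lambda d/2$ edges.
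\end{enumerate}
In the sparse range, whp the following also hold.
\begin{enumerate}[nosep]
\item[(G3)] A set $S$ of neighbours of one vertex spans at most $10|S|$ edges if $|S|\le d/\lambda^2$, and at most $c_0\lambda|S|/8$ edges if $|S|\le c_0d/50$.
\item[(G4)] For every vertex set $X$ with $|X|\le n/\lambda^{10}$, at most $\lambda^{10}|X|(p|X|+1)$ edges $e$ have $|B(e)\cap X|\ge2$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.} For every graph $F$ with at most $nd/10$ edges,
\begin{equation}\label{eq:contain}
\Pr(F\subseteq G)\le(2p)^{|F|}.
\end{equation}
To see this, condition on $F'\subseteq G$ for a proper subgraph $F'$ of $F$, and let $uv\in F-F'$. If $uv\in G$, choose an oriented edge $xy\notin F'$ with no end equal or adjacent to $u$ or $v$, and replace $uv,xy$ by $ux,vy$. There are at least $nd/2$ choices and at most $d^2$ ways back. So $uv$ is present with conditional probability at most $2p$. In particular, a pair has codegree at least $j$ with probability at most $(4e\lambda/j)^j$ for $j\le nd/20$. Hence all codegrees are at most $50\lambda$ except with probability $n^{-90}$.

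Condition on $uv\in G$, and let $a_i$ be the probability that its codegree is $i$. Switch one common neighbour as in the proof of Theorem~\ref{thm:main}(b). From codegree $i+1$ there are $(i+1)(1-O(p))nd$ choices. From codegree $i$ there are at most $d^3$ ways back, and at least $(1-O(p))d^3$ if all codegrees are at most $50\lambda$. So for suitable $\lambda_\pm=(1\pm O(p))\lambda$,
\[
\lambda_-(a_i-n^{-80})\le(i+1)a_{i+1}\le\lambda_+a_i .
\]
Iterate these inequalities away from the mean, and let $P_\pm$ be Poisson variables with means $\lambda_\pm$. We obtain
\[
a_i\le C\sqrt\lambda\,\Pr(P_+=i)\quad(i\ge\lambda_+),\qquad a_i\le C\sqrt\lambda\,\Pr(P_-=i)+n^{-70}\quad(i\le\lambda_-).
\]
Since $p=o(\theta^2)$, Poisson tail bounds give (G0). Given $\varepsilon'>0$, for small $c_0$ they also bound the expected number of edges of codegree below $c_0\lambda$ by $Cn^{3/2}\lambda e^{-(1-\varepsilon')\lambda}+o(1)$. This tends to zero for small $\varepsilon'$ because $\lambda\ge(3/2+\varepsilon)L$, which proves (G1).

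For (G2), pass to the binomial subgraph of \citet{dfrs}. Whp it contains all but $o(d)$ edges at each vertex. Apply Chernoff's inequality, with a union bound over at most $4^n$ pairs of sets in the first case. In the second case, first expose the neighbourhood of the vertex in the subgraph, and then take a union bound over $e^{O(d)}$ pairs of sets.

For (G3), by \eqref{eq:contain} the expected number of $j$-sets inside a neighbourhood that span at least $m\le\lambda d$ edges is at most
\[
n\,(2ed/j)^j\,(epj^2/m)^m .
\]
For $21\le j\le d/\lambda^2$ and $m=10j$, this is at most $n(C(j/d)^4)^j$. For $d/\lambda^2<j\le c_0d/50$ and $m=\lceil c_0\lambda j/8\rceil$, it is at most $n(2e\lambda^22^{-c_0\lambda/8})^j$. Both bounds sum to $o(1)$, and sets with $j\le20$ are trivial.

For (G4), let $x,x'\in B(e)\cap X$ be distinct. Start from $e$, and follow at most two triangles to $x$ and at most two to $x'$. Each new vertex is adjacent to two earlier ones. This gives a \emph{witness}: a subgraph with $j\le6$ vertices and $2j-3$ edges that contains $x$ and $x'$ and whose edges are within distance two of $e$. By (G1), an edge lies in the witnesses of only $O(\lambda^2)$ edges $e$.

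If (G4) fails for a nonempty $X$, there are therefore $m=\lceil\lambda^7|X|(p|X|+1)\rceil$ edge-disjoint witnesses. As in \citet{et}, \eqref{eq:contain} bounds the probability of this by $(C|X|^2p\lambda^4)^m/m!\le e^{-m}\le n^{-2|X|}$. Sum over $X$. \done

\section{The removal process}

\begin{lemma}\label{lem:process}
Fix a graph $G$ that satisfies (G1). Whp over the clocks:
\begin{enumerate}[nosep]
\item[(P1)] Every vertex lies in at most $C\theta d$ triangles removed by time $4\tau$, and in at least $c\theta d$ triangles removed in $(\tau,2\tau]$.
\item[(P2)] Every edge of $G$ has at least $c_0\lambda/2$ cherries in $G_{4\tau}$. At most $C\theta\lambda d$ edges of any partner graph of $G$ are removed by time $4\tau$.
\end{enumerate}
For each edge $e$ of $G$ there is an event, called ``$e$ \emph{deviates}'', that has probability at most $\exp(-\lambda^{1/60})$ and depends only on the clocks of triangles within bounded distance of $e$, such that:
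\begin{enumerate}[nosep]
\item[(P3)] If $e$ does not deviate, it has between $c_1\theta^2\lambda$ and $C_1\theta^2\lambda$ cherries in each $W_i$. If moreover all edges within distance one of $e$ have codegree $(1\pm\theta^2)\lambda$, then $e$ has $(1-8\theta+O(\theta^2))\lambda$ cherries in $G_{4\tau}$.
\end{enumerate}
Call $e$ \emph{bad} if some edge within distance two of it deviates. In the sparse range, whp:
\begin{enumerate}[nosep]
\item[(P4)] Every vertex lies in $B(e)$ for at most $\lambda^{-1000}d$ bad edges $e$.
\end{enumerate}
\end{lemma}

\noindent\emph{Proof.} Call a triangle \emph{active} if its clock rings by time $4\tau$. Only active triangles are removed by then. An active triangle is certainly removed if it shares no edge with another active triangle.

A vertex lies in $\Theta(\lambda d)$ triangles. By Chernoff's inequality, $\Theta(\theta d)$ of them are active, and $\Theta(\theta d)$ ring in $(\tau,2\tau]$. Count the pairs of active triangles that share an edge and of which the first contains the vertex. This count has mean $O(\theta^2d)$, and its expected partial derivatives of positive order are $O(1)$. The Kim--Vu inequality with $\Lambda=L^2$ gives (P1).

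The number of active triangles that share an edge with a cherry over $e$ is binomial with mean $O(\theta\lambda)$. It exceeds $c_0\lambda/6$ with probability at most $(C\theta)^{c_0\lambda/6}=n^{-\omega(1)}$, and each such triangle destroys at most three cherries. The number of active triangles that meet the edges of a given partner graph is binomial with mean $O(\theta\lambda d)$. This gives (P2).

For (P3), let $A$ range over the cherries over $e$, and consider the following counts.
\begin{itemize}[nosep]
\item $Y_1$ counts pairs $(A,T)$ with $T$ active and sharing an edge with $A$.
\item $Y_2$ counts such pairs together with another active triangle that shares an edge with $A\cup T$.
\item $Y_3^i$ counts triples $(A,T,T')$ in which $T$ and $T'$ are edge-disjoint, do not contain $e$, contain the first and second edge of $A$ respectively, and ring in the interval that defines $W_i$.
\item $Y_4$ counts the same triples with $T$ and $T'$ merely active, together with a third active triangle that shares an edge with $T\cup T'$.
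\end{itemize}
The number of cherries destroyed by time $4\tau$ lies between $Y_1-Y_2$ and $Y_1$. The number of cherries in $W_i$ lies between $Y_3^i-Y_4$ and $Y_3^i+1$. By (G1),
\[
\E Y_1=O(\theta\lambda),\qquad \E Y_2=O(\theta^2\lambda),\qquad \E Y^i_3=\Theta(\theta^2\lambda),\qquad \E Y_4=O(\theta^3\lambda).
\]
Under the extra hypothesis of (P3), $\E Y_1=8\theta\lambda+O(\theta^3\lambda)$.

A triangle shares an edge with at most three cherries over $e$ and with $O(\lambda)$ triangles, and each triangle is active with probability $O(\theta/\lambda)$. So each count is a polynomial in $O(\lambda^3)$ independent indicators whose expected partial derivatives of positive order are $O(1)$. Say that $e$ deviates if one of the counts differs from its mean by more than $\theta^3\lambda$. The Kim--Vu inequality with $\Lambda=\lambda^{1/50}$ gives the probability bound, and (P3) follows.

Finally, fix a vertex $x$. The number of bad edges $e$ with $x\in B(e)$ has mean at most $d\lambda^{O(1)}\exp(-\lambda^{1/60})$. It depends on $d\lambda^{O(1)}$ clocks, each of which changes it by at most $\lambda^{O(1)}$. In the sparse range $\lambda$ is at most a power of $\log n$, so McDiarmid's inequality and a union bound give (P4). \done

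\end{document}
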